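# Good models resolving Hilbert schemes and moduli of sheaves over semistable degenerations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\to C$ be a projective semistable degeneration of surfaces. After a base change, we construct proper semistable Deligne–Mumford models of its Hilbert schemes of points which map to the relative Hilbert scheme $\operatorname{Hilb}^m(X/C)$. The good models of Tschanz and of Maulik–Ranganathan do not in general admit such a map. Our construction uses no stability condition on sheaves, and applies to every bounded open family of sheaves or complexes on $X/C$. For K3 surfaces it gives semistable, logarithmically symplectic models of moduli spaces of Gieseker stable sheaves with coprime invariants, in every rank including zero.

## 1. Introduction

When a surface degenerates, its Hilbert schemes of points and its moduli spaces of sheaves degenerate with it, but the limits supplied by the relative moduli spaces are highly singular. Expanded degenerations are normally used to discard these limits and put better ones in their place. Here we use them to resolve the relative moduli space itself.

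**Setup and motivation.** Let $k$ be algebraically closed of characteristic zero. Let $C$ be a smooth affine curve with an étale function $t$ vanishing only at $0$, and put $C^\circ=C\setminus\{0\}$. Let $X\to C$ be a flat projective family of connected surfaces, smooth over $C^\circ$, with polarisation $H$. We assume that $X$ is smooth and that $X_0$ is a reduced simple normal crossings divisor. We call $X$ a *K3 degeneration* if its general fibre is a K3 surface and $\omega_{X/C}\cong\mathcal O_X$.

A *base change* $C'\to C$ is given by $t=t'^e$. A Deligne–Mumford stack over $C'$ is *semistable* if it is smooth, its fibres away from $0$ are smooth, and its special fibre is a reduced simple normal crossings divisor.

Tschanz [T2] constructs proper semistable models of $\operatorname{Hilb}^m(X^\circ/C^\circ)$, which are logarithmically symplectic in the K3 case. They parametrise subschemes of the smooth loci of expansions of $X_0$. Such a model does not map to $\operatorname{Hilb}^m(X/C)$, already for $m=2$. On $\{xy=s^2\}\times\mathbb A^1_z$, take the points $(s,s,0)$ and $(-s,-s,cs)$. Their smoothly supported limit is independent of $c$, whereas their limit in the Hilbert scheme is the tangent direction $(2:2:-c)$.

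This raises two questions. Is there a good model which does map to the relative Hilbert scheme? And is there one for other moduli spaces of sheaves?

**Main results.** We answer both questions positively.

**Theorem 1.1.** *For every $m\ge1$ there are a base change $C'\to C$, a Deligne–Mumford stack $\widetilde{\mathfrak H}^m$ which is proper and semistable over $C'$, and a morphism*
$$\widetilde{\mathfrak H}^m\longrightarrow \operatorname{Hilb}^m(X/C)\times_CC'.$$
*This morphism is an isomorphism over the open set of subschemes whose ideal has finite projective dimension on its fibre, and in particular over $C^\circ$. For a K3 degeneration, $\widetilde{\mathfrak H}^m$ carries a closed, nowhere degenerate relative logarithmic 2-form.*

This follows from a general statement. Let $\mathfrak D$ be Lieblich's stack [Lie] of relatively perfect complexes on $X/C$ without negative self-extensions. It contains the stack of coherent sheaves as an open substack. Its objects need not be perfect on $X_0$.

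**Theorem 1.2.** *Let $\mathfrak N\subset\mathfrak D$ be any open substack of finite type and let $L$ be a line bundle on $X$. There are a base change $C'$, a stack of expansions $\mathfrak C\to C'$ with family $\pi\colon\mathfrak X\to X\times_C\mathfrak C$, an extension $L(\phi)$ of $L$ to $\mathfrak X$, and an open substack $\widetilde{\mathfrak N}$ of the stack of perfect complexes on $\mathfrak X/\mathfrak C$ with determinant $L(\phi)$, with the following properties.*

1. *The morphism $R\pi_*\colon\widetilde{\mathfrak N}\to\mathfrak N\times_CC'$ is proper and of Deligne–Mumford type. Over $C^\circ$ it is the inclusion of the locus with determinant $L$.*
2. *If $\mathbb E\in\widetilde{\mathfrak N}$ has image $F$, and $J$ is a line bundle on the fibre of $X$, then $\operatorname{Ext}^i(\mathbb E,\mathbb E\otimes\pi^*J)\to\operatorname{Ext}^i(F,F\otimes J)$ is injective for $i\le0$.*

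Determinants are always fixed up to line bundles from the base.

**Theorem 1.3.** *Let $N$ be an open subspace of the moduli space of simple objects of $\mathfrak D$ which is proper over $C$. After a base change, the locus of determinant $L$ in $N|_{C^\circ}$ has a proper Deligne–Mumford model $\widetilde N\to N\times_CC'$ parametrising perfect complexes on expansions. For a K3 degeneration, $\widetilde N$ is semistable and carries a closed, nowhere degenerate relative logarithmic 2-form.*

*Such an $N$ exists for Gieseker stable sheaves of positive dimension, rank $r\ge0$, determinant $L$ and Euler characteristic $\chi$, whenever $\gcd(r,L\cdot H,\chi)=1$.*

The case $r=0$ includes Beauville–Mukai systems. Theorem 1.2 applies equally to bounded open families of Bridgeland semistable objects; see [LLL+] for these.

We do not prove that $R\pi_*$ is projective. When there are strictly semistable objects, we therefore obtain a stack which is proper over $\mathfrak N$, but we do not construct a good moduli space for it. Unlike [T2], we also need a base change.

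The proof replaces $F$ by a high syzygy, which is maximal Cohen–Macaulay. We show that a smoothing of such a sheaf is canonically the direct image of a vector bundle on an expansion. Grothendieck duality then turns this bundle back into a perfect complex with direct image $F$.

**Background.** Expansions were applied to Hilbert schemes in [LW, GHH, GHHZ] when $X_0$ has no triple points, and in [MR, T1, T2] in general. Shafi and Tschanz [ST] globalise the type III construction, and [HHZ, KH] treat generalised Kummer varieties. The closest predecessor of Theorem 1.1 is Nagai's resolution of the relative Hilbert square of a type II degeneration [Nag]. For sheaves of higher rank, see [GL] and [Kuh], which concern degenerations without triple points, and the foundations in [DHK+].

Our model is the theory for nodal curves, where Gieseker bundles map properly to torsion-free sheaves [Gie, NS, Kau]. We apply Gieseker's condition in two successive directions. The passage to syzygies is in the spirit of [AB], and the polyhedral construction of $\mathfrak C$ follows the method of [MR]. Removing obstructions by modifications at points is classical [Art], and the 2-form is Mukai's [Muk].

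**Organisation.** Section 2 collects facts on nodal curves and valuation rings. Section 3 constructs the expansions, lifts Cohen–Macaulay sheaves to them, and studies the tropical data of a lift. Section 4 proves that the stack of lifts is proper. Section 5 deduces Theorem 1.2, and Section 6 proves Theorems 1.1 and 1.3.

## 2. Background

### 2.1 Tropical perspective

Number the components $Y_1,\dots,Y_s$ of $X_0$. Let $\Sigma$ be the dual complex, with barycentric coordinates $b_1,\dots,b_s$. On a triangle $ijl$ with $i<j<l$, put $u=b_j$ and $v=b_l$. We call $v$ the *height*, the edge $v=0$ the *base*, and the edges $u=0$ and $u=1-v$ the *sides*.

A *chart* is an affine neighbourhood $U$ of the corresponding triple point which meets only the strata through that point. It is taken étale over $\mathbb A^3$ by equations $y,x,z$ of $Y_i,Y_j,Y_l$ with $xyz=t$. Put $w=xy$. Then $U$ is a family of nodal curves $xy=w$ over the family of nodal curves $wz=t$.

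We write $\omega$ for the dualising sheaf of a fibre.

### 2.2 Sheaves on nodal curves

**Theorem 2.1** (Faltings [Fal, §3]). *Let $R$ be a complete noetherian local ring and $w\in\mathfrak m_R$. Let $F$ be a finite $R$-flat module over $R[[x,y]]/(xy-w)$ whose closed fibre is torsion-free, of the same rank on both branches. Then $F$ is the sum of a free module and a module with relation matrix $\begin{pmatrix}x&\Phi\\ \Psi&y\end{pmatrix}$, where $\Phi,\Psi$ are square matrices over $\mathfrak m_R$ with $\Phi\Psi=\Psi\Phi=w$.*

If $R$ is a domain, $w\neq0$ and $\Phi=\operatorname{diag}(m_a)$, the second summand is the sum of the ideals $(x,m_a)$.

**Corollary 2.2.** *Let $V\supset k$ be a valuation ring and $0\ne w\in\mathfrak m_V$. On a scheme étale over $\{xy=w\}$, a finitely presented $V$-flat sheaf with torsion-free closed fibre is, étale locally at the node, a sum $\bigoplus(x,m_a)$ with $m_a\in V$ dividing $w$.*

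*Proof.* Work étale locally and descend to a local ring $R$ essentially of finite type over $k$. Finite modules over a noetherian local ring are isomorphic if their completions are. So Theorem 2.1 gives a presentation near the node over $\widehat R$, and Artin approximation gives one over the henselisation of $R$. The strict henselisation of $V$ is a valuation ring with the same value group, and over it $\Phi$ can be diagonalised. ∎

A *chain* is a chain of projective lines. Vector bundles on a chain are sums of line bundles. We call a bundle $E$ on a chain *full* if it is globally generated and $H^1(E^\vee)=0$. Equivalently, each summand has non-negative multidegree of total degree at most one. This is Gieseker's condition. It implies that $H^1(E)=0$, and that no non-zero section of $E$ or $E^\vee$ vanishes at a smooth point of each end component, the two points being distinct.

**Lemma 2.3.** *Let $q$ be a proper morphism of noetherian schemes with $Rq_*\mathcal O=\mathcal O$, whose fibres are points or chains. Let $E$ be locally free along the fibre over $z$ and full on it. Over a neighbourhood of $z$, the sheaf $E$ is full on all fibres, $R^1q_*E=0$, and $q^*q_*E\to E$ is surjective. If $E$ is trivial on the fibre, it is trivial over a neighbourhood of $z$.*

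*Proof.* The functor $R^1q_*$ is right exact, so it kills $E$ and $E^\vee$ near $z$. It then kills $\mathfrak m_zE$, so all sections on the fibre extend. ∎

### 2.3 Models over valuation rings

Let $V$ be a valuation ring with fraction field $K$. Let $Z$ be flat and finitely presented over $V$, with reduced fibres of pure dimension two. A *model* of a torsion-free sheaf $G_K$ on $Z_K$ is a finitely presented flat extension with pure fibres. We use the fact that a finitely generated $V$-flat sheaf on $Z$ is finitely presented [RG, I.3.4.6].

**Lemma 2.4.**

1. *A model is determined by its stalks at the generic points of the fibres. Near the closed fibre, the generic points of that fibre suffice.*
2. *For any injection $G_K\subset\mathcal O_{Z_K}^n$, the sheaf $G_K\cap\mathcal O_Z^n$ is a model.*
3. *Every finitely presented extension $\mathcal G$ of $G_K$ maps to a unique model $\mathcal G^\natural$ which equals $\mathcal G/\mathrm{torsion}$ wherever the latter is locally free. We call $\mathcal G^\natural$ the hull.*

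*Proof.* (1) Let $\mathcal G$ be a model and $0\ne c\in V$. A germ of a function which is non-zero at the generic points of a fibre is a non-zero-divisor on that fibre of $\mathcal G$. By flatness it is one on $\mathcal G/c\mathcal G$. So divisibility by $c$ can be tested at these generic points.

(2) The quotient $\mathcal O^n/(G_K\cap\mathcal O^n)$ has no $V$-torsion, so it is flat and finitely presented. The fibres of the kernel therefore embed in $\mathcal O^n$.

(3) The sheaf $\mathcal G^\vee$ is finitely generated, being locally the kernel of a map of free sheaves. Apply (2) to the injection given by its generators. The local rings at generic points of fibres are valuation rings, so $\mathcal G/\mathrm{torsion}$ is free there. By (1) the local constructions are unique and glue. ∎

## 3. The expanded constructions

### 3.1 Scheme construction

**Definition 3.1.** An *arrangement* $\Upsilon$ consists of finite sets $\{0,1\}\subset\Lambda_l\subset[0,1]$ and, for each triangle $ijl$, finitely many lines $u=nv+c$ with $n\in\mathbb Z$. We require that:

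- the lines include the sides and the lines $u=h$ for $h\in\Lambda_j$;
- they meet the base only at points with $u\in\Lambda_j$;
- they cross in the closed triangle only at heights in $\Lambda_l$.

We subdivide each triangle by its lines and by the lines $v=h$, $h\in\Lambda_l$. We subdivide each edge $il$, $i<l$, at the points with $b_l\in\Lambda_l$. A *strip* is the part of a triangle between consecutive heights. For $0<h<1$, the *level* $(l,h)$ is the subset of $\Sigma$ where $b_l=h$ and $b_{l'}=0$ for all $l'>l$.

Any finite set $\mathscr L$ of lines containing the sides *generates* an arrangement. Let $\Lambda_1$ be the set of their intercepts $c$ lying in $[0,1]$. Put $\mathscr L_l=\mathscr L\cup\{u=h:h\in\Lambda_l\}$, and obtain $\Lambda_{l+1}$ from $\Lambda_l$ by adding the heights in $[0,1]$ of all crossings in $\mathscr L_l$. In the triangle $ijl$, use the lines $\mathscr L_j$. In particular, any two arrangements have a common refinement.

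**The blow-ups.** Let $Q$ be a sharp toric monoid and $\mathbf t\in Q$. A *family of arrangements* has $\mathbf t$ in place of $1$, has heights and intercepts in $Q^{\rm gp}$, and has constant combinatorial type on the interior of the dual cone. It defines a toroidal modification of $X\times_{\mathbb A^1}\operatorname{Spec}k[Q]$.

Let $S$ be a $C$-scheme with a homomorphism $Q\to\mathcal O_S$, written $a\mapsto s^a$, such that $s^{\mathbf t}=t$. The pullback $\pi\colon\mathcal X\to X_S$ of this modification is an *expansion*. Over a chart it factors as
$$\mathcal X\xrightarrow{\ q\ }\mathcal X'\xrightarrow{\ \rho\ }U_S .$$
To describe the factors, let $B=\{wz=t\}$ over $S$. Let $\mathcal B\to B$ have one affine piece $z'w'=s^{h'-h}$, with $z'=z/s^h$, for each strip $[h,h']$. Then $\mathcal X'=U_S\times_B\mathcal B$.

A line $u=nv+c$ crossing the strip gives a monomial $m=s^cz^n$ dividing $w$ on that piece. The cell between consecutive lines with monomials $m,m'$ gives the open subset $x'y'=m'/m$ of $\mathcal X$, where $x'=x/m$. Away from the triple points, $\pi$ has the same form as $\rho$.

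Thus $\mathcal X$ is flat over $\mathcal B$ and over $S$, with reduced Gorenstein fibres. Both $q$ and $\rho$ insert chains at nodes, so $R\pi_*\mathcal O=\mathcal O$ and $\omega_{\mathcal X/S}=\pi^*\omega_{X_S/S}$. For perfect complexes $\mathbb E$ on $\mathcal X$ and $P$ on $X_S$, adjunction and Grothendieck duality give
$$R\!\operatorname{Hom}(\pi^*P,\mathbb E)=R\!\operatorname{Hom}(P,R\pi_*\mathbb E),\qquad R\!\operatorname{Hom}(\mathbb E,\pi^*P)=R\!\operatorname{Hom}(R\pi_*\mathbb E,P).\tag{3.1}$$

**Setting terminology.** An expanded fibre has one component $Y_p$ for each vertex $p$ of $\Upsilon$. We call it a *main*, *edge* or *face* component according as $p$ is a vertex of $\Sigma$, or is interior to an edge or a triangle.

A height $h$ gives a component $B_h$ of the fibre of $\mathcal B$, and a strip gives a node. The *chain of the strip* is the fibre of $q$ over the point $x=y=0$ above this node.

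A continuous function $\phi$, affine with integer slopes on the cells of $\Upsilon$, defines a line bundle $\mathcal O(\phi)$. Our sign convention is $\mathcal O(-\min(u,nv+c))=(x,s^cz^n)\mathcal O$. We put $L(\phi)=\pi^*L\otimes\mathcal O(\phi)$.

A *test ring* is a valuation ring $V$ over $C$ with algebraically closed fraction field and $0\ne t\in\mathfrak m_V$. Arrangements make sense with coordinates in its value group $\Gamma$. Each belongs to a family with $Q\subset\Gamma_{\ge0}$, and so defines an expansion over $V$.

### 3.2 Lifting Cohen–Macaulay sheaves

**Definition 3.2.** A pure sheaf $E$ of positive rank on an expanded fibre is *admissible* if it is locally free along the singular locus, full on the general fibre of $\pi$ over each double curve of $X_0$, and full on the chain of each strip.

A sheaf $M$ on a fibre of $X$ is of *CM type* if it is pure of dimension two and maximal Cohen–Macaulay along the singular locus. A *lift* of $M$ is an admissible sheaf $E$ with an isomorphism $R\pi_*E\cong M$.

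For flat families these conditions are imposed on geometric fibres. They are open, by Lemma 2.3 and because nodes of $\mathcal B$ specialise to nodes. They are preserved by pullback to a refinement.

**Lemma 3.3.** *Let $E$ be admissible.*

1. *The sheaves $q_*E$ and $\pi_*E$ are pure, $R^1q_*E$ and $R^1\pi_*E$ have finite length, and $R^2\pi_*E=0$.*
2. *The map $\pi_*\mathcal End(E)\to\mathcal End(\pi_*E)$ is injective.*
3. *A lift of $M$ is locally free along $\pi^{-1}(\operatorname{Sing}X_0)$. It equals $\pi^*M$ wherever $M$ is locally free, also in families.*

*Proof.* By Lemma 2.3, $E$ is full on all but finitely many fibres of $q$. A local section which vanishes on the main components vanishes at both ends of the general chain over each double curve, hence on the edge components. In the same way, a section vanishing on the main and edge components vanishes on the face components. This proves purity. The rest of (1) follows from Lemma 2.3 and the Leray spectral sequence for $\rho\circ q$.

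An endomorphism which is zero on $\pi_*E$ is zero on the main and edge components, where $\pi_*E$ generates $E$ generically. It is then zero on the pure sheaf $q_*E$, which generates $E$ generically on the face components. This proves (2).

For (3), the double dual $E^{\vee\vee}$ is admissible. Since $R^1\pi_*E=0$, we have $\pi_*(E^{\vee\vee})/M=\pi_*(E^{\vee\vee}/E)$. This finite length sheaf vanishes where $M$ has depth two, because $\pi_*(E^{\vee\vee})$ is pure. Where $M$ is locally free, (3.1) gives maps $\pi^*M\to E\to\pi^*M$ with composite the identity, and the ranks agree. ∎

**Proposition 3.4.** *Over a discrete valuation ring with $t\ne0$, two lifts of the same family $\mathcal M$ to the same expansion coincide.*

*Proof.* Both are generated by $\mathcal M$ at the generic points of the main and edge components. Their direct images under $q$ are models by Lemma 3.3(1), so they agree by Lemma 2.4(1). These direct images generate the lifts at the generic points of the face components. Apply Lemma 2.4(1) again. ∎

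For existence we need a flattening lemma.

**Lemma 3.5.** *Let $V$ be a test ring and $B=\operatorname{Spec}V[w,z]/(wz-s)$, with $0\ne s\in\mathfrak m_V$. Let $Z$ be affine and étale over $\mathbb A^1_B$, or over $\{xy=m\}$ for a monomial $m$. Let $\mathcal G$ be a model on $Z$ which is locally free at the generic points of the fibre over the node of $B$.*

*After inserting finitely many heights, the hull $\mathcal G'$ of the pullback of $\mathcal G$ to $Z\times_B\mathcal B$ has the following form at each point above a node of the closed fibre of $\mathcal B$. It is free if $Z\to B$ is smooth at that point. Otherwise it is étale locally a sum $\bigoplus(x,m_a)$ with monomials $m_a$ dividing $m$.*

*Proof.* The conclusion at a node persists when further heights are inserted. An inverse limit of non-empty finite sets is non-empty. So it suffices to show that the conclusion holds eventually along each compatible system $\beta$ of nodes.

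Let $V_\beta=\varinjlim\mathcal O_{\mathcal B,\beta}$. Given a non-zero Laurent polynomial in $z$, insert all heights at which two of its terms have equal valuation. At each node it is then one of its terms times a unit. Hence $V_\beta$ is a valuation ring whose non-zero elements are monomials times units, and $V_\beta\otimes_VK=K(z)$.

Using generators of $\mathcal G^\vee$, write $\mathcal G=G_K\cap\mathcal O^n$. This is a subbundle where $\mathcal G$ is locally free. By the hypothesis and Lemma 2.4, we also have $\mathcal G'=G_K\cap\mathcal O^n$ near the closed fibre.

Over $V_\beta$, the quotient $\mathcal O^n/(G_K\cap\mathcal O^n)$ is torsion-free, hence flat and finitely presented. So its kernel is flat with torsion-free closed fibre. It is free at smooth points, and Corollary 2.2 describes it at the node. The flat quotient and this description descend to a neighbourhood of $\beta$ on some $\mathcal B$, where the kernel is $\mathcal G'$. ∎

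**Proposition 3.6.** *A family $\mathcal M$ of CM type over a test ring $V$ has a lift $\mathcal E$ on some expansion. If $\det M_K\cong L$, then $\det\mathcal E\cong L(\phi)$ for some $\phi$.*

*Proof.* *The double curves.* At the generic point of a double curve, $X_V$ is a nodal curve $wz=t$ over a Gauss valuation ring with value group $\Gamma$. By Corollary 2.2, $\mathcal M$ is étale locally $\bigoplus(z,s_a)$ with $s_a\in V$. Include the valuations of the $s_a$ among the heights. Over this generic point, $\pi^*\mathcal M/\mathrm{torsion}=\bigoplus(z,s_a)\mathcal O$ is then locally free and full. Its direct image is $\mathcal M$, compatibly with base change.

*The triple points.* In a chart, the sheaf $\mathcal F'=(\rho^*\mathcal M)^\natural$ now satisfies the hypothesis of Lemma 3.5 on each strip. Insert the heights given by that lemma. Then choose an arrangement containing all the heights found so far, together with the lines of all the monomials $m_a$.

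Put $\mathcal E=(q^*\mathcal F')^\natural$ over the charts, and $\mathcal E=(\pi^*\mathcal M)^\natural$ away from the triple points. On overlaps both have the generic stalks of $\pi^*\mathcal M/\mathrm{torsion}$, so they glue. Above the nodes of $\mathcal B$, the sheaf $\mathcal E$ is free or of the form $\bigoplus(x,m_a)\mathcal O$. It is therefore locally free there, and full on the chain of each strip.

*The remaining points.* On the singular locus of the closed fibre, $\mathcal E$ now fails to be locally free at finitely many points at most, each interior to a double curve. Near such a point, $\mathcal X$ is smooth of relative dimension one over some $\{x'y'=s\}$. Lemma 3.5 prescribes a subdivision of the corresponding edge of $\Upsilon$. Refine $\Upsilon$ accordingly and replace $\mathcal E$ by the hull of its pullback. The result is admissible.

*The direct image.* By construction there is a map $\mathcal M\to R\pi_*\mathcal E$. On the closed fibre, $M_0\to\pi_*E_0$ is an isomorphism outside finitely many singular points. At those points $M_0$ has depth two and $\pi_*E_0$ is pure, so it is an isomorphism there too. The cone therefore restricts to $R^1\pi_*E_0[-1]$ on the closed fibre, and so is a shifted $V$-flat sheaf. It vanishes over $K$, hence is zero.

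*The determinant.* By resolution of singularities, the data descend to a smooth variety $S$ with a normal crossings divisor, outside which all the $s^a$ are invertible and $\det\mathcal E\cong L$. The expansion over $S$ is toroidal, and the Cartier divisor of this isomorphism lies in its boundary. It is therefore given by a piecewise affine function. ∎

**Removing obstructions.** We use the following facts from [Lie, LO]. The obstruction to extending a perfect complex along a square-zero extension of a flat family lies in $\operatorname{Ext}^2$, and the extensions form a torsor under $\operatorname{Ext}^1$. The trace carries both to the corresponding data for the determinant.

A *modification* of $M$ at $n$ points is the kernel $M'$ of a surjection onto the structure sheaf of $n$ distinct smooth points at which $M$ is locally free. Since $\pi$ is an isomorphism near these points, lifts $E$ of $M$ correspond to lifts $E'$ of $M'$. The correspondence holds in families and preserves determinants.

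**Lemma 3.7.** *Let $E$ be a lift of $M$ over a field, with determinant $L(\phi)$, and let $n\ge\dim\operatorname{Hom}(M,M\otimes\omega)$. There is a modification at $n$ points of $X_0(k)$, avoiding any given nowhere dense closed set, for which the trace-free group $\operatorname{Ext}^2(E',E')_0$ vanishes. Then $E'$ extends, with its determinant, over any infinitesimal deformation of the expansion and $L(\phi)$.*

*Proof.* The group is dual to the space of trace-free maps $E\to E\otimes\omega$ which preserve the chosen hyperplanes in the fibres of $E$. By Lemma 3.3(2), the trace-free maps form a space of dimension at most $n$, and a non-zero one is non-scalar at a general point of some main component. Each successive point and hyperplane can thus be chosen to lower the dimension, until it is zero. ∎

### 3.3 The tropical data of a lift

Let $E$ be a lift with determinant $L(\phi)$, on the fibre given by a rational arrangement. By fullness, $\phi$ is convex along the edges of $\Sigma$ and along horizontal segments in the triangles. Let $G$ be the set of interior points of these edges and segments at which it bends.

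The *charge* of a vertex $p$ of $\Upsilon$ which is not a vertex of $\Sigma$ is
$$c_p=-\operatorname{ch}_2(E)\cdot[Y_p].$$
All other points have charge zero. Both $G$ and $c$ are unchanged by refinement. A level is *charged* if it contains a point of $G$ on an edge of $\Sigma$, or if its total charge is non-zero.

**Proposition 3.8.** *Let $W$ be the union of the components on a level $(l,h)$.*

1. *If $p\notin G$ is interior to a triangle, then $c_p\ge0$. If $c_p=0$, then $E$ is trivial on all fibres of $q|_{Y_p}$.*
2. *If the level contains no point of $G$ on an edge of $\Sigma$, its total charge is non-negative.*
3. *Suppose the level is not charged. In each triangle $ijl$, for $v$ near $h$, the bends of $\phi(\cdot,v)$, counted with multiplicity, are given by continuous functions $0<g_1(v)\le\dots\le g_d(v)<1-v$. Each sum $g_1+\dots+g_a$ is concave.*
4. *Suppose moreover that all the $g_a$ are affine near $h$. Then all charges on the level vanish. On each fibre of $\pi|_W$, the bundle $E$ is a sum of trivial line bundles and the bundles $\mathcal O(-\min(u,g_a))$.*

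*Proof.* (2) Let $D=Y_l\cap\bigcup_{i<l}Y_i$, a nodal curve. The projection $f\colon W\to D$ factors through a $\mathbb P^1$-bundle $W'\to D$, by a map which is $q$ over the nodes of $D$. Let $J$ be the pullback of $\mathcal O_{W'}(-1)$, so that $\chi(J)=0$. Riemann–Roch gives
$$2\sum_pc_p=-\chi(E|_W\otimes J)-\chi(E^\vee|_W\otimes J).$$
The bundle $E$ is trivial on the general fibres of $f$. Arguing as in Lemma 3.3(1), both sheaves on the right have $f_*=R^2f_*=0$ and $R^1f_*$ of finite length. So the total charge is non-negative, and if it vanishes then $Rf_*(E|_W\otimes J)=0$.

(1) Apply the same computation to $Y_p\to B_h$, with $J$ the ideal of a section. If $c_p=0$, it shows that $E$ is trivial on the smooth fibres. On the two toric fibres $E$ is full of degree zero, hence trivial.

(3) The vanishing above says that the direct image of $E|_W$ on $W'$ is pulled back from $D$. In particular $E$ is trivial on the smooth fibres of $f$. A reducible fibre over a smooth point of $D$ lies in the chain of a strip and has degree zero, so $E$ is trivial there too.

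Now work at a node of $D$. By Lemma 3.7 we may assume that $E$ extends to a family $\mathcal E$ over a complete discrete valuation ring, smoothing the given arrangement. All derived fibres of $Rq_*\mathcal E$ over points of $B_h$ equal one complex $F$ on $D$. Looking at a general point shows that $F$ is a torsion-free sheaf. So $\mathcal F'=Rq_*\mathcal E$ is a sheaf, flat over $\mathcal B$ along $W'$.

Let $\mathcal B\to\mathcal B''$ contract $B_h$ to a node $\beta$, and let $\kappa\colon\mathcal X'\to\mathcal X''=U\times_B\mathcal B''$ be the induced map. We claim that $\mathcal F'$ descends to a sheaf $\mathcal F''$ flat over $\mathcal B''$.

As in Lemma 2.3, $R^1\kappa_*$ kills $\mathcal F'$ and $\mathfrak m_\beta\mathcal F'$. So local generators of $F$ lift to generators of $\mathcal F'$. The kernel of the resulting surjection is again flat over $\mathcal B$, and is pulled back from $D$ along $W'$. Repeating this gives three terms of a resolution of $\mathcal F'$ by trivial bundles. Its matrices descend to $\mathcal X''$, where they resolve $F$ on the fibre over $\beta$. Their cokernel is flat by the local criterion, which proves the claim.

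Let $\Phi$ be the matrix attached to $\mathcal F''$ by Theorem 2.1. For rational $v$ near $h$, let $g_1(v)\le\dots\le g_d(v)$ be the valuations of its elementary divisors for the monomial valuation of height $v$. By fullness, $\mathcal F''$ generates $\mathcal E$ over the general chain at that height. So these numbers are the bends of $\phi(\cdot,v)$.

They lie in $(0,1-v)$ because $\Phi$ and $\Psi$ vanish at $\beta$. The sum $g_1+\dots+g_a$ is the valuation of the ideal of $a\times a$ minors. It is thus a minimum of affine functions of $v$.

(4) The $g_a$ are now affine on the union of the two adjacent strips. Each ideal of minors is therefore generated by a monomial, and $\Phi$ is equivalent to a diagonal matrix of monomials $m_a$. Modulo torsion, the pullback of $\mathcal F''$ is the sum of a free sheaf and the line bundles $(x,m_a)\mathcal O$. It equals $\mathcal E$ in codimension one, hence everywhere over the completed local ring at the node.

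On a face component of $W$, each of these line bundles is pulled back from a curve, so the charge vanishes. On an edge component, $E$ is trivial on all fibres of $f$, so the charge vanishes as well. ∎

We call a level *critical* if it is charged or if some $g_a$ bends there. Every point of non-zero charge lies on a critical level. A point of a triangle with $0<v<1$ is *distinguished* if it lies on a side, lies in $G$, or has non-zero charge.

**Definition 3.9.** By descending induction on $j$, let $A_j$ consist of:

- the numbers $0$ and $1$;
- the heights $h$ of the critical levels $(j,h)$;
- the numbers $u(p)$, for distinguished points $p$ of triangles $ijl$ with $v(p)\in A_l$.

Put $A(E)=\bigcup_jA_j$, a finite subset of $[0,1]$.

Fix an integer $\nu\ge2$. For a finite set $\{0,1\}\subset A\subset[0,1]$, let $\Upsilon_A$ be the arrangement generated by the lines with $|n|\le\nu$ through the points of $A\times A$.

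**Proposition 3.10.** *Let $\mathcal E$ be a family of lifts with determinant $L(\phi)$ over a local base, with closed fibre $E$. Suppose that the segments of $G$ have $|n|\le\nu$, and that the arrangement refines $\Upsilon_{A(E)}$. Then $\mathcal E$ and $\phi$ descend to the expansion given by $\Upsilon_{A(E)}$.*

*Proof.* This arrangement contains every critical level, and has every point of non-zero charge as a vertex. Between consecutive critical heights, $G$ consists of segments whose lower ends have both coordinates in $A(E)$. Here we use that an end on the base is a vertex of $\Sigma$ or a bend along the base. So $G$ lies in the 1-skeleton.

We may assume that the base is noetherian, and work locally on $X$. In a chart, first forget the superfluous lines and then the superfluous heights. Both steps contract chains.

The curves contracted in the first step are of two kinds. Some are double curves of edges outside $G$, on which $E$ is full of degree zero. The others are fibres of components $Y_p$ with $p$ removed. On these $E$ is trivial, by Proposition 3.8(1) if $p$ is interior and by Proposition 3.8(4) if $p$ is on the base.

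The second step removes non-critical levels. The bundle is trivial on the contracted curves by Proposition 3.8(4), because the lines $u=g_a(v)$ belong to $\Upsilon_{A(E)}$. Away from the triple points only this step occurs.

Lemma 2.3 now gives the descent. The descended sheaf is admissible and has the same direct image on $X$. ∎

The next result says that no part of $A(E)$ cancels when vertices collide.

**Proposition 3.11.** *Consider a family of lifts with determinant $L(\phi)$ over a discrete valuation ring with $t=0$. Let the closed fibre have the type of the interior of a cone, and let the generic fibre have the type of a face. Realise them on rational arrangements $\tau_\epsilon\to\tau_0$, and let $A^\epsilon$ and $A^0$ be the resulting sets. Then $A^\epsilon\to A^0$ in the Hausdorff metric.*

*Proof.* Each component of the generic fibre specialises to the reduced union of the components whose vertices tend to its vertex. So, away from the vertices of $\Sigma$,
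$$c^0_p=\sum_{p'\to p}c^\epsilon_{p'}.\tag{3.2}$$
Also, when convex functions with integer slopes converge, their bends converge in the interior of the interval. This applies to $\phi$ along edges, and along any convergent sequence of horizontal segments.

*Charged levels.* A limit level containing an edge point of $G^0$ is a limit of charged levels. Suppose that the limit level $(j,h)$ contains no such point. By (3.2), its total charge is the sum of two kinds of terms. These are the total charges of the levels $(j,h_\epsilon)$ tending to it, and the charges of interior points of triangles $ijl$ tending to it on their bases. All these terms are non-negative by Proposition 3.8(1) and (2). So the level is charged exactly when one of them is positive.

*Other critical levels.* Suppose that the limit level is not charged. For small $\epsilon$, a fixed interval around $h$ then contains no charged height, and the functions $g^\epsilon_a$ are defined on it. They converge. By Proposition 3.8(3), each limit function is near $h$ either one of the $g_a^0$ or a side of the triangle. Their partial sums are concave with integer slopes. So the limit level is critical exactly when critical levels tend to it.

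*Induction.* We show that $A^\epsilon_j\to A_j^0$ by descending induction on $j$. By the above, a critical limit height is a limit either of critical heights or of numbers $u(p_\epsilon)$ with $c_{p_\epsilon}>0$. Both belong to $A_j^\epsilon$.

Let $p$ be distinguished in the limit, with $v(p)\in A^0_l$. If $p$ lies on a side or in $G^0$, it is a limit of such points at any heights in $A_l^\epsilon$ tending to $v(p)$. Otherwise (3.2) makes it a limit of points of positive charge, and these lie on critical levels. So every element of $A^0_j$ is approximated.

Conversely, a limit in $(0,1)$ of critical heights is critical. Let $p_\epsilon\to p$ be distinguished points with $v(p_\epsilon)\in A_l^\epsilon$ and $0<u(p)<1$. If $v(p)=0$, the level $(j,u(p))$ is charged. If $v(p)>0$, then $v(p)\in A^0_l$ by induction, and $p$ is distinguished by (3.2) and Proposition 3.8(1). In both cases $u(p)\in A_j^0$. ∎

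## 4. The stack construction

### 4.1 The stack of expansions

The sets $\{0=a_0<\dots<a_{d+1}=1\}$ form an open $d$-simplex, whose boundary faces are identified affinely with smaller ones. After barycentric subdivision, the sets $A$ with $|A|\le\nu$ thus form a finite complex of embedded simplices.

The lines and heights of $\Upsilon_A$ depend continuously and piecewise affinely on $A$. Choose a rational triangulation such that, on each open simplex, they are affine and all their order and incidence relations are constant.

There are finitely many ways of assigning integer slopes of absolute value at most $\nu$ to the cells. Within a simplex, each assignment comes from a continuous function over a rational affine subspace. Subdivide so that these loci are subcomplexes. We obtain a finite complex $T$ of embedded simplices. Its points are the pairs $(A,\phi)$ with $|A|\le\nu$ and $\phi$ such a function on $\Upsilon_A$, vanishing at the first vertex of $\Sigma$.

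Choose $e$ so that, at every vertex of $T$, all heights, intercepts and coefficients of $\phi$ lie in $\frac1e\mathbb Z$. Let $C'$ be given by $t=t'^e$. For a simplex $\delta$ with vertices $\tau_0,\dots,\tau_d$, send an affine function $f$ on $\delta$ to $(ef(\tau_i))_i$. This defines a family of arrangements with $Q=\mathbb N^{d+1}$. Put
$$\mathfrak C_\delta=\big[(C'\times_{\mathbb A^1}\mathbb A^{d+1})/\mathbb G_m^d\big],\qquad t'=t_0\cdots t_d,$$
where the torus preserves the product.

Faces give open immersions, along which these stacks glue to a stack $\mathfrak C$. The expansions and the line bundles $L(\phi)$ are equivariant, and glue to a family $\mathfrak X\to\mathfrak C$ with a line bundle $L(\phi)$.

The map $\mathfrak C\to C'$ is logarithmically étale, and is an isomorphism away from $0$. For a test ring $V$ over $C'$, the $V$-points of $\mathfrak C$ are the pairs $(A,\phi)$ as above with values in $\Gamma$, and they have no automorphisms.

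### 4.2 The stability condition

Let $\mathfrak P$ be an open substack of finite type of the stack of sheaves of CM type on $X/C$.

**Definition 4.1.** Let $E$ be a lift with determinant $L(\phi)$, over a point in the stratum of $\mathfrak C$ belonging to $\delta$. We call $E$ *stable* if $A(E)=A$ for $(A,\phi)$ in the interior of $\delta$. Away from $0$ there is no condition. Let $\widetilde{\mathfrak P}$ be the stack of stable lifts of objects of $\mathfrak P$.

If the equality holds at one interior point, then all points used in Definition 3.9 are vertices of $\Upsilon_A$. The equality is then a statement about incidences, so it holds at every interior point.

**Lemma 4.2.** *The stack $\widetilde{\mathfrak P}$ is open in the stack of admissible sheaves on $\mathfrak X/\mathfrak C$ with determinant $L(\phi)$. In particular it is algebraic, quasi-separated and locally of finite type.*

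*Proof.* The functor $R\pi_*$ commutes with base change, so the condition $R\pi_*E\in\mathfrak P$ is open. The charges are locally constant over each stratum, so stability is constructible. It is preserved under generisation by Proposition 3.11. ∎

### 4.3 Properness

A *test point* of $\mathfrak P$ is an object over a test ring whose generic fibre has determinant $L$.

**Lemma 4.3.** *Let $\{S_\alpha\to\mathfrak P\}$ be a set of affine schemes of finite type such that every test point factors through one of them. Then a finite subset has the same property.*

*Proof.* Otherwise, for each finite set $I$ of indices, choose a test point over a ring $V_I$ which factors through no $S_\alpha$ with $\alpha\in I$. Test rings are strictly henselian, so these points lift to a fixed smooth affine cover $S\to\mathfrak P$.

Choose an ultrafilter containing all the sets $\{I:\alpha\in I\}$. The ultraproduct $V$ of the $V_I$ is a test ring and carries a test point. This gives a $V$-point of some $S\times_{\mathfrak P}S_\alpha$, an affine scheme of finite type. Its finitely many equations are then solved in $V_I$ for almost all $I$, which is a contradiction. ∎

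**Proposition 4.4.** *For $\nu$ sufficiently large, the reduced closure $\mathfrak Z$ of the locus $t\ne0$ in $\widetilde{\mathfrak P}$ is proper over $\mathfrak P\times_CC'$.*

*Proof.* *Existence of limits.* By Proposition 3.6, every test point factors through an affine scheme of finite type which carries a lift with determinant $L(\phi)$. By Lemma 4.3, finitely many of these schemes suffice. So there is a common bound $\nu$ for $|A(E)|$, for the slopes of $\phi$, and for the slopes of the segments of $G$.

Given a test point over $C'$, normalise $\phi$ by subtracting a constant. The pair $(A(E),\phi)$ defines a $V$-point of $\mathfrak C$. Pull the lift back to a common refinement and apply Proposition 3.10. This gives a $V$-point of $\widetilde{\mathfrak P}$.

*Uniqueness of limits.* Take two stable lifts of the same family over a discrete valuation ring with $t\ne0$. After a finite extension they agree on a common refinement, by Proposition 3.4. So they have the same $\phi$ and the same $A(E)$. By stability they define the same map to $\mathfrak C$, and so they are uniquely isomorphic.

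*Finite type.* Apply Lemma 4.3 to the smooth affine charts of $\widetilde{\mathfrak P}$. We obtain a quasi-compact open substack to which all test points lift. Each point of $\mathfrak Z$ over $0$ is a limit along a discrete valuation ring with $t\ne0$. By uniqueness it lies in this open substack.

Away from $0$ the morphism is a closed immersion. For a morphism of finite type, the valuative criteria need only be checked on discrete valuation rings whose generic point lies in a given dense open substack [Sta, Tag 0CQL]. The proposition follows. ∎

**Theorem 4.5.** *For $\nu$ sufficiently large, $R\pi_*\colon\widetilde{\mathfrak P}\to\mathfrak P\times_CC'$ is proper and of Deligne–Mumford type.*

*Proof.* Choose $n\ge\dim\operatorname{Hom}(M,M\otimes\omega)$ for all $M\in\mathfrak P$. Let $\mathfrak Q$ be the stack, of finite type, of objects of $\mathfrak P$ together with a modification at $n$ points. Choose a larger open substack $\mathfrak P'$ of finite type, consisting of sheaves of CM type and containing all these modifications. Take $\nu$ and $\mathfrak Z'$ as in Proposition 4.4 for $\mathfrak P'$.

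By Lemma 3.7, every point of $\widetilde{\mathfrak P}$ over $0$ has a modification at which $\widetilde{\mathfrak P}'\to\mathfrak C$ is smooth. This modification lies in $\mathfrak Z'$. So $\mathfrak Q\times_{\mathfrak P'}\mathfrak Z'$ surjects onto $\widetilde{\mathfrak P}$, which is therefore of finite type.

We check the valuative criterion for a family $\mathcal M$ over a discrete valuation ring, with a stable lift at the generic point. If $t\ne0$, Proposition 4.4 applies.

If $t=0$, apply Lemma 3.7 to the generic fibre, using points at which the closed fibre of $\mathcal M$ is locally free. The chosen hyperplanes extend over the ring and define a modification $\mathcal M'$. Stable lifts of $\mathcal M$ and of $\mathcal M'$ correspond, and the generic lift of $\mathcal M'$ lies in the closed substack $\mathfrak Z'$. By Proposition 4.4 it extends after enlarging the ring, uniquely up to unique isomorphism. This proves properness.

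By Lemma 3.3(2), the relative automorphism groups are subgroups of the tori $\mathbb G_m^d$. They are proper, hence finite. ∎

## 5. Constructing stacks of complexes

*Proof of Theorem 1.2.* Let $S\to\mathfrak N$ be a smooth affine cover and $F$ the corresponding complex on $X_S$. Resolve $F$ by a bounded above complex whose terms are finite sums of powers of $H$. Fix an even integer $n$ such that the fibres of $F$ have no cohomology in degrees below $2-n$. Truncating the resolution gives a triangle
$$P\longrightarrow F\longrightarrow M[n],\tag{5.1}$$
where $P$ consists of the terms of degree greater than $-n$.

The sheaf $M$ is flat over $S$. Its fibres are second syzygies, so they are maximal Cohen–Macaulay. Adding a trivial summand, we may assume that they have full support. Choose $\mathfrak P$ containing them. Take $\mathfrak C$ and $\widetilde{\mathfrak P}$ from Theorem 4.5, for the line bundle $L\otimes(\det P)^{-1}$.

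**Relating the stacks.** Fix an expansion over an $S$-scheme, and work in the derived $\infty$-category so that cones are functorial.

Suppose that $\mathbb E$ is perfect and $R\pi_*\mathbb E\cong F$. By the first identity in (3.1), the triangle (5.1) lifts uniquely to a triangle
$$\pi^*P\longrightarrow\mathbb E\longrightarrow E[n].\tag{5.2}$$
Conversely, suppose that $E$ is perfect and $R\pi_*E\cong M$. By the second identity, the connecting map $M[n]\to P[1]$ lifts uniquely, and this again determines (5.2). So perfect complexes over $F$ and perfect complexes over $M$ are equivalent, with $\det\mathbb E=\det\pi^*P\otimes\det E$.

Define $\widetilde{\mathfrak N}$ by requiring that $R\pi_*\mathbb E\in\mathfrak N$ and that $E$ be a stable lift of $M$. Such an $E$ is a vector bundle by Lemma 3.3(3), so the condition is open by Lemma 4.2.

The condition does not depend on the point of $S$ chosen above $F$. Indeed, over a local ring of $X$, any free resolution is the sum of a minimal one and a split exact one, so $E$ changes locally only by trivial summands. The charges are also unchanged, since $\operatorname{ch}_2(\pi^*P)$ vanishes on edge and face components.

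**Comparing extensions.** Consider the maps induced by $R\pi_*$ on $R\!\operatorname{Hom}(-,-\otimes\pi^*J)$. By (3.1), they are isomorphisms when either argument is $\pi^*P$. By (5.2), the maps
$$R\!\operatorname{Hom}(\mathbb E,\mathbb E\otimes\pi^*J)\to R\!\operatorname{Hom}(F,F\otimes J),\qquad R\!\operatorname{Hom}(E,E\otimes\pi^*J)\to R\!\operatorname{Hom}(M,M\otimes J)$$
therefore have the same cone. By Lemma 3.3(2), the second cone has no cohomology in negative degrees. This proves (2).

In particular, $\mathbb E$ has no negative self-extensions. So $\widetilde{\mathfrak N}$ is open in the fixed determinant locus of Lieblich's algebraic stack for $\mathfrak X/\mathfrak C$. By construction,
$$S\times_{\mathfrak N}\widetilde{\mathfrak N}\cong S\times_{\mathfrak P}\widetilde{\mathfrak P},$$
and (1) follows from Theorem 4.5. ∎

## 6. Hilbert schemes, K3 surfaces and minimal models

From now on $\mathfrak N$ consists of simple objects, so it is a $\mathbb G_m$-gerbe over an algebraic space $N$. Let $\widetilde N$ be the rigidification of $\widetilde{\mathfrak N}$ by the scalars. By Theorem 1.2, it is a Deligne–Mumford stack, proper over $N\times_CC'$.

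### 6.1 Semistability and symplectic structure

**Proposition 6.1.** *Suppose that $H^0(\omega)\to\operatorname{Hom}(F,F\otimes\omega)$ is surjective, and that either $F$ has non-zero rank or $H^1(\mathcal O)=0$. Then $\widetilde N\to\mathfrak C$ is smooth at all points above $F$, and so $\widetilde N\to C'$ is semistable there.*

*Proof.* By Theorem 1.2(2), $H^0(\omega)$ surjects onto $\operatorname{Hom}(\mathbb E,\mathbb E\otimes\omega)$. Serre duality applies because $\mathbb E$ is perfect, and shows that the trace $\operatorname{Ext}^2(\mathbb E,\mathbb E)\to H^2(\mathcal O)$ is injective. The trace on $\operatorname{Ext}^1$ is surjective by the second hypothesis. So $\mathbb E$ deforms along any infinitesimal deformation of its point of $\mathfrak C$, with the prescribed determinant. Semistability follows from the equation $t'=t_0\cdots t_d$. ∎

**Proposition 6.2.** *For a K3 degeneration, $\widetilde N$ is semistable and carries a closed, nowhere degenerate relative logarithmic 2-form.*

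*Proof.* On every fibre $\omega$ is trivial and $H^1(\mathcal O)=0$, so Proposition 6.1 applies everywhere. By Theorem 1.2(2) and duality, $\operatorname{Ext}^i(\mathbb E,\mathbb E)$ is one-dimensional for $i=0,2$ and vanishes for $i\notin\{0,1,2\}$. The relative $\mathcal Ext^1$ is therefore locally free and commutes with base change. Since $\mathfrak C\to C'$ is logarithmically étale,
$$T^{\log}_{\widetilde N/C'}=T_{\widetilde N/\mathfrak C}=\mathcal Ext^1_{\mathfrak X/\mathfrak C}(\mathbb E,\mathbb E).$$
Composition followed by the trace gives an alternating pairing on this bundle. It is perfect at every point by Serre duality.

Over $C^\circ$ this is Mukai's form, which is closed [Muk, Ina]. That locus is dense, so the form is closed everywhere. ∎

### 6.2 Hilbert schemes and Gieseker moduli spaces

*Proof of Theorem 1.1.* Take $L=\mathcal O$. Choose $\mathfrak N$ consisting of simple sheaves and containing the ideals of colength $m$. Put
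$$\widetilde{\mathfrak H}^m=\operatorname{Hilb}^m(X/C)\times_N\widetilde N.$$
This stack is Deligne–Mumford and proper over $C'$. Since the fibres of $X$ are Cohen–Macaulay, $\operatorname{Hom}(I_Z,I_Z\otimes\omega)=H^0(\omega)$. By Propositions 6.1 and 6.2, semistability and the 2-form will follow once $\widetilde{\mathfrak H}^m\to\widetilde N$ is shown to be étale.

Let $\mathbb E'$ be a deformation, over an Artin ring, of a point above an ideal $I_Z$ on $X_0$. Put $F'=R\pi_*\mathbb E'$, and let $\Omega$ be the complement of $Z$ and the triple points. Over $\Omega$, the sheaf $F'$ is invertible, and Lemma 3.3(3) gives $\pi^*F'=\mathbb E'\cong\mathcal O(\phi)$.

On the closed fibre this bundle is trivial. So $\phi$ is affine on every edge of $\Sigma$, and its values $\phi_i$ at the vertices satisfy $\sum_i\phi_i\,Y_i\cdot Y_j\cdot H=0$ for all $j$. By the maximum principle on the connected complex $\Sigma$, the $\phi_i$ are equal. Hence $\phi$ vanishes on the 1-skeleton of $\Sigma$, and $F'|_\Omega$ is trivial.

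The trivialisation is unique up to a scalar. It extends across the finite complement to a map $F'\to\mathcal O$, injective on the closed fibre. So $F'$ is the ideal of a unique flat deformation of $Z$. The same argument applies on smooth fibres, and proves étaleness.

Finally, if $I_Z$ has finite projective dimension, then its syzygy $M$ is locally free. By Lemma 3.3(3) its only lift is $\pi^*M$, also in families. This forces $A=\{0,1\}$ and $\phi=0$. That pair is a vertex $\delta$ of $T$, with $\mathfrak C_\delta=C'$. So the morphism is an isomorphism over this locus. ∎

*Proof of Theorem 1.3.* The first assertions follow from Theorem 1.2 and Proposition 6.2. It remains to construct $N$ for Gieseker stable sheaves.

Let $p(n)$ be their Hilbert polynomial and $d=L\cdot H$. If $r=0$, then $p(n)=dn+\chi$, so semistable sheaves are stable on every fibre. We take for $N$ Simpson's relative moduli space [Sim].

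Let $r>0$. Consider the open and closed family of pure sheaves with
$$\chi(F(nH))=\chi(F(Y_i+nH))=p(n)\quad\text{for all }i.\tag{6.1}$$
For positive integers $a_0,\dots,a_s$, put $\mathcal V=\mathcal O^{a_0}\oplus\bigoplus\mathcal O(Y_i)^{a_i}$, and define stability using the Hilbert polynomial of $F\otimes\mathcal V$. Over $C^\circ$ this is Gieseker stability. The semistable sheaves have a projective moduli space over $C$, by [Sim, Theorem 4.7] applied to modules over $\mathcal End(\mathcal V)$.

As the $a_i$ vary, the semistable sheaves have uniformly bounded maximal slope, so they form a bounded family [Sim, Theorem 1.1]. Their saturated subsheaves of equal twisted slope are bounded by Grothendieck's lemma [HL, Lemma 1.7.9]. Equality of reduced Hilbert polynomials is a linear condition on the $a_i$. Choose the $a_i$ outside the finitely many proper subspaces which arise.

A proper subsheaf $F'$ with the same reduced polynomial as $F$ would then satisfy (6.1) with $\lambda p$ in place of $p$, for some $0<\lambda<1$. Comparing linear terms and using the maximum principle, $F'$ has the same rank $\lambda r$ on all components. The integer-valued polynomial $\chi(F'(nH))-\lambda r\chi(\mathcal O(nH))$ is linear with slope $\lambda d$. So $\lambda r$, $\lambda d$ and $\lambda\chi$ are all integers, contradicting the coprimality.

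Thus all semistable sheaves are stable, and their moduli space is the required $N$. ∎

### 6.3 Minimal models

Since our good models map to the relative moduli spaces, they control the singularities of those spaces.

**Corollary 6.3.** *Let $X$ be a K3 degeneration. Let $N$ be $\operatorname{Hilb}^m(X/C)$, or one of the projective moduli spaces of Section 6.2. Let $\overline N$ be the normalisation of the closure in $N\times_CC'$ of the locus of determinant $L$ over $C^\circ$. Then $\overline N$ is projective over $C'$, has canonical singularities and trivial canonical class, and the pair $(\overline N,\overline N_0)$ is log canonical.*

*Proof.* The top power of the 2-form, multiplied by $dt'$, trivialises the canonical bundle of the good model. Its stabilisers are trivial in codimension one, because they are generically trivial and the special fibre is reduced.

Its coarse space therefore has trivial canonical class and quotient singularities, and forms a log canonical pair with its special fibre. It maps properly and birationally to $\overline N$. The volume form generates the canonical sheaf of $\overline N$ in codimension one, so this map is crepant. The assertions follow. ∎
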